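\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{booktabs,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist{topsep=5pt,itemsep=3pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathcal F}

\title{\Large Optimal Spanning-Tree Embeddings in Nearly Linear Time:\\[3pt]
Logarithmic, Prioritized, and Ramsey Stretch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an algorithm that samples, in expected time
$O(m\log n+n\log^2 n)$, a spanning tree of a weighted graph in which
every pair of vertices has expected stretch $O(\log n)$.  Hajiaghayi
recently proved that this stretch, conjectured by Alon, Karp, Peleg, and
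West, is attainable, using $O(n^4+nm)$ operations for each tree of the
distribution.  The best stretch known in nearly linear time was
$O(\log n\log\log n)$.

The sampled tree satisfies two stronger guarantees, whose existence is
also new.  For any given ranking of the vertices, all pairs containing
the $j$th vertex have expected stretch $O(\log 2j)$, independently of $n$.
For every $k\geq1$, each vertex has stretch $O(k)$ to all other vertices
simultaneously with probability at least $(2n)^{-1/k}$.  The second
guarantee removes the factor $\log\log n$ from the Ramsey spanning trees
of Abraham, Chechik, Elkin, Filtser, and Neiman.  Both stretch bounds are
optimal up to constants.  We also obtain distance distributions on $O(n)$
spanning trees, and capacity distributions with prioritized congestion in
time $\widetilde O(m^2)$.

The proof equips Hajiaghayi's petals with a scale function that never
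increases during the recursion.  Sources are chosen by independent coins,
and one estimate for a single vertex controls the expected stretch, the
Ramsey probability, and the running time.
\end{abstract}

\section{Introduction}

Low-stretch spanning trees allow a problem on a graph to be moved to a
tree inside that graph.  They are often used as a step in a fast
algorithm, such as a Laplacian solver, so the time needed to find the tree
matters as well as its stretch.

Alon, Karp, Peleg, and West~\cite{AKPW} conjectured that every $n$-vertex
graph has a random spanning tree with expected stretch $O(\log n)$ on each
edge.  After the work of~\cite{EEST,ABN08}, Abraham and Neiman~\cite{AN}
reached average stretch $O(\log n\log\log n)$ in time
$O(m\log n\log\log n)$.  Hajiaghayi~\cite{Haj} proved the conjecture.
His algorithm takes a vector of edge demands and builds one tree of small
weighted stretch in $O(n^4+nm)$ arithmetic operations.  The distribution
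is assembled from $O(m\log m)$ such calls.  He left open whether
logarithmic stretch can be obtained in nearly linear time.

When the tree need not be a subgraph, more is known than the uniform bound
$O(\log n)$.  Random hierarchies in the style of Fakcharoenphol, Rao, and
Talwar~\cite{FRT} can favor designated vertices~\cite{EFNprio}, and they
approximate all distances from a given vertex with substantial
probability~\cite{MN}.  We show that spanning trees admit the same
guarantees up to constant factors, and that such trees can be sampled
directly in nearly linear time.

\subsection{Results}

Let $G=(V,E)$ be a connected simple graph with $n\geq2$ vertices, $m$
edges, and lengths $\ell_e>0$.  Write $B_G(v,\rho)$ for the closed ball of
radius $\rho$ around $v$.  Spanning trees keep the lengths $\ell$, so
$d_T\geq d_G$ always holds.

\begin{theorem}[Sampling theorem]
\label{thm:main}
There are an absolute constant $C$ and a randomized algorithm that, given
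$G$, $\ell$, and a probability measure $\mu$ on $V$, returns a spanning
tree $T$ in expected time $O(m\log n+n\log^2n)$ such that the following
hold.
\begin{enumerate}[label=(\roman*)]
\item For all distinct $u,v\in V$,
\[
 \E\,d_T(u,v)\leq
 C\,d_G(u,v)\,\log\frac{2}{\mu\bigl(B_G(v,d_G(u,v))\bigr)}.
\]
\item For every $v\in V$ and all real $k\geq1$ and $\rho\geq0$,
\[
 \Pr\bigl[d_T(u,v)\leq Ck\max\{\rho,d_G(u,v)\}\text{ for all }u\in V\bigr]
 \geq\left(\frac{\mu(B_G(v,\rho))}{2}\right)^{1/k}.
\]
\end{enumerate}
\end{theorem}

The algorithm does not depend on $k$ or $\rho$, and its running time does
not depend on the ratio between edge lengths.  Three choices of $\mu$ and
of the pair $u,v$ illustrate part~(i).
\begin{itemize}
\item \emph{Logarithmic stretch.}  For uniform $\mu$, every pair has
expected stretch at most $C\log(2n)$.
\item \emph{Prioritized stretch.}  Given a ranking $v_1,\dots,v_n$, take
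$\mu(v_j)$ proportional to $j^{-2}$.  Every pair containing $v_j$ has
expected stretch at most $2C\log(2j)$.  In particular, $s$ terminals can
be given expected stretch $O(\log 2s)$ to all vertices.
\item \emph{Scaling stretch.}  For uniform $\mu$, a pair for which
$B_G(v,d_G(u,v))$ has at least $\varepsilon n$ vertices has expected
stretch at most $C\log(2/\varepsilon)$.
\end{itemize}
Averaging the two measures gives all three bounds for one distribution,
at the cost of a factor two.  Part~(ii) has the following consequence.

\begin{corollary}[Ramsey spanning trees]
\label{cor:ramsey}
Let $k\geq1$.  For every nonempty $U\subseteq V$ there are a spanning tree
$T$ and a set $U'\subseteq U$ with $|U'|\geq|U|^{1-1/k}$ such that
$d_T(u,v)\leq2Ck\,d_G(u,v)$ for all $v\in U'$ and $u\in V$.  Moreover,
there is a family of at most $kn^{1/k}$ spanning trees in which every
vertex has one tree giving it stretch at most $2Ck$ to all of $V$.
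\end{corollary}

The sampler also gives explicit distributions.  For capacities $c_e>0$ and
$f\in T$, let $L_T(f)$ be the capacity in $G$ of the cut between the two
components of $T-f$.  Put $L_T(f)=0$ for $f\notin T$.

\begin{theorem}[Explicit distributions]
\label{thm:explicit}
Let $\mu$ be a positive probability measure on $V$.
\begin{enumerate}[label=(\roman*)]
\item In expected polynomial time one can compute a distribution on $O(n)$
spanning trees that satisfies Theorem~\ref{thm:main}(i) with $9C$ in place
of $C$.
\item For any positive capacities, in expected time
$O(m^2\log^2n+mn\log^3n)$ one can compute a distribution on $O(m\log n)$
spanning trees with
\[
 \E\,L_T(f)\leq6C\,c_f\,\log\frac2{\mu(u)+\mu(v)}
 \qquad(f=uv\in E).
\]
The same bound holds for a distribution on at most $m$ of these trees.
\end{enumerate}
\end{theorem}

For uniform $\mu$, part~(ii) yields an $O(\log n)$-competitive oblivious
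routing along spanning trees.  For a ranking, it yields competitive ratio
$O(\log 2j)$ on every edge incident to $v_j$.  Table~\ref{tab:compare}
compares these results with earlier ones.

\begin{table}[ht]
\centering\small
\begin{tabular}{lll}
\toprule
Guarantee for spanning trees & Earlier bound & This paper\\
\midrule
Time for one tree of stretch $O(\log n)$ & $O(n^4+nm)$ \cite{Haj}
  & $O(m\log n+n\log^2n)$\\
Stretch in nearly linear time & $O(\log n\log\log n)$ \cite{AN}
  & $O(\log n)$\\
Stretch from $s$ terminals & $\widetilde O(\log s)$ \cite{EFNterm}
  & $O(\log s)$\\
Scaling stretch & $\widetilde O(\log^2(1/\varepsilon))$ \cite{ABN15}
  & $O(\log(1/\varepsilon))$\\
Ramsey stretch for $n^{1-1/k}$ vertices & $O(k\log\log n)$ \cite{ACEFN}
  & $O(k)$\\
Support for stretch $O(\log n)$ & $m$ \cite{Haj} & $O(n)$\\
Time for the capacity distribution & $\widetilde O(mn^4)$ \cite{Haj}
  & $\widetilde O(m^2)$\\
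\bottomrule
\end{tabular}
\caption{Comparison with earlier work.  Times count arithmetic operations.}
\label{tab:compare}
\end{table}

\paragraph{What is not improved.}
The construction of~\cite{Haj} is deterministic and comes with a
bit-complexity analysis.  Ours is randomized and is analyzed with
unit-cost real arithmetic.  We have not optimized constants: the proof
gives $C<10^{30}$, whereas the constant stated in~\cite{Haj} is $10^{15}$.

\subsection{Related work}

\paragraph{Petal decompositions.}
Petals, and the device of halving the lengths along a path, are due to
Abraham and Neiman~\cite{AN}.  The closest work to ours is
Hajiaghayi's~\cite{Haj}.  From it we take the recursion on protected
geodesics, the definition of a petal, and the witness estimates in the
proof of Lemma~\ref{lem:petal}.  We also take the doubling of inherited
rates and the telescoping over occupied bands of scales.  All of these are
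reproved here in the form we need.  The scale function, the rules for
choosing sources and radii, and the analysis for a single vertex are new.
A different nearly linear sampler, with stretch $O(\log^5n)$, was given by
Dorkofikis et al.~\cite{DHP}.

\paragraph{Random partitions.}
Carving with exponentially distributed radii goes back to
Bartal~\cite{Bartal} in this setting, and telescoping logarithms of ball
sizes is central to~\cite{FRT}.  Kyng, Probst Gutenberg, and
Rieder~\cite{KPR} analyze random shifts across scales for trees that need
not be subgraphs.  We share their viewpoint of fixing the rate at each
level and letting the cluster radii adapt to the graph.  Terminal and
prioritized embeddings are studied in~\cite{EFNterm,EFNprio}, and their
relation to scaling distortion in~\cite{BFN}.

\paragraph{Ramsey embeddings and tree covers.}
Mendel and Naor~\cite{MN} obtained stretch $O(k)$ for $n^{1-1/k}$ points
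by padding a point at all scales of a random hierarchy.  Abraham et
al.~\cite{ACEFN} proved the spanning version with stretch
$O(k\log\log n)$.  Very recently, Elkin and Shabat~\cite{ES} constructed
spanning tree covers of size $\widetilde O_\varepsilon(n^{1/k})$ with
stretch $(2+\varepsilon)k$, and almost-Ramsey covers with stretch
$(4+\varepsilon)k$.  Their constants are far better than ours, but the
tree serving a vertex depends on the other endpoint or on the distance
scale.  In Corollary~\ref{cor:ramsey} one tree serves the vertex at all
scales.  Filtser and Zuzic~\cite{FZ} combine expected and Ramsey
guarantees by ball carving for hop-constrained embeddings into
non-spanning trees.

\paragraph{Explicit distributions.}
The passage from stretch to congestion is that of R\"acke~\cite{Racke} and
Andersen and Feige~\cite{AF}.  Charikar et al.~\cite{CCGGP} used packing
methods to obtain distributions on $O(n\log n)$ non-spanning trees.  Our
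support bound $O(n)$ is a short application of the matrix sparsification
theorem of de Carli Silva, Harvey, and Sato~\cite{SHS}, and that step
applies to any distribution on spanning trees.

\paragraph{Organization.}
Section~\ref{sec:approach} outlines the argument and
Section~\ref{sec:prelim} states the algorithm.
Sections~\ref{sec:geometry} and~\ref{sec:charges} contain the geometric
and probabilistic estimates.  Sections~\ref{sec:time}
and~\ref{sec:stretch} deduce Theorem~\ref{thm:main} and
Corollary~\ref{cor:ramsey}.  Section~\ref{sec:explicit} proves
Theorem~\ref{thm:explicit}, and Section~\ref{sec:lower} records lower
bounds.

\section{Our approach and techniques}
\label{sec:approach}

As in~\cite{Haj}, an instance is an induced subgraph with a protected
shortest path.  Petals are cut from it until only the path remains, and
each petal becomes a new instance.  Two features of that algorithm stand
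in the way of Theorem~\ref{thm:main}.  It selects sources by the masses of
balls in the residual graph, which change after every cut.  Its analysis
also lets the entropy of some vertices pay for others, so it bounds only a
weighted sum of stretches.

\paragraph{A monotone scale.}
Let $h$ be the distance from the root $o$ when the protected path has half
its length.  We use the function $\phi=2h-d(o,\cdot)$.  It is Lipschitz
and is within a factor three of the distance to the protected path.
Unlike that distance, it is monotone: when the petal of a source $p$
captures $v$, the value $\phi(v)$ drops by at least
$\frac{13}{16}\phi(p)$.  It is therefore natural to scan the possible
sources in decreasing order of $\phi$.

\paragraph{Sources without ball computations.}
The algorithm works in rounds with a rate $\Lambda$ that at least doubles
each time.  A scanned vertex $p$ becomes a source with probability about
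$e^{\Lambda\phi(p)}$ times its share of the mass among vertices of scale
$O(\phi(p))$.  These shares are computed once per instance, by prefix
sums.  Radii are exponential with rate $\Theta(\Lambda)$.  When a radius
comes out too large, the scan stops until the next round.  The law of the
radii therefore needs no truncation, and a ball of radius $\rho$ stays
intact in a round with probability at least $e^{-O(\Lambda\rho)}$.

\paragraph{One sum for three guarantees.}
Fix a vertex $v$, and let $x_j$ be the value of $\Lambda\phi(v)$ in round
$j$.  We prove $\E\sum_jx_j=O(\log(2/\mu(v)))$.  When $x_j$ is large,
either the scale of $v$ is likely to drop, or little mass remains near
$v$.  When $x_j$ is bounded, a capture usually makes progress of a second
kind: the scale falls to the radius at which the nearby mass is
concentrated, so some of that mass leaves the neighborhood of $v$.  This
avoids paying a constant for every distance scale.

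Separating $v$ from a vertex at distance $d$ has probability
$O(\Lambda d)$ and costs $O(\phi(v)+d)$, so the sum bounds the expected
stretch.  The algorithm does work at $v$ only in rounds with $x_j\geq4$,
so the sum also bounds the running time.  Finally, the estimate survives
when each round is conditioned on padding $v$.  Jensen's inequality then
gives the Ramsey probability.

\section{Preliminaries and the sampling algorithm}
\label{sec:prelim}

We identify a vertex set $Y$ with the subgraph it induces, and write $d_Y$
and $B_Y$ for its distances and closed balls under $\ell$.  We write
$\log$ for the natural logarithm and $\lg$ for the binary one.  Arithmetic
operations, comparisons, exponentiation, and drawing a uniform or
exponential variable take unit time.  The algorithm uses the measure
\[
 \nu(v)=\frac{\mu(v)}2+\frac1{2n}.
\]

\paragraph{Instances.}
An \emph{instance} $(X,o,P)$ consists of a connected set $X\subseteq V$, a
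root $o\in X$, and a shortest path $P$ of $X$ that starts at $o$, called
the \emph{protected path}.  Halve the lengths of the edges of $P$, and let
$h(u)$ be the resulting distance from $o$ to $u$ in $X$.  No path loses
more than half its length, so $h=d_X(o,\cdot)/2$ on $P$, and $P$ remains
shortest.  Fix a shortest-path tree $S$ from $o$ for the modified lengths
that contains $P$.  The \emph{tail} $Q_u$ is the path of $S$ from the last
ancestor of $u$ on $P$ to $u$.  Define
\[
 t(u)=d_X(u,P),\qquad
 \phi(u)=2h(u)-d_X(o,u),\qquad
 M(u)=\nu\{y\in X:\phi(y)\leq5\phi(u)\}.
\]
We call $\phi$ the \emph{scale}.  These data are fixed when the instance
is created.  Each instance starts from the original lengths $\ell$, and
the halved lengths serve only to define $h$ and $S$.

\paragraph{Petals.}
A \emph{residual} is a set $Y$ with $P\subseteq Y\subseteq X$ that is
closed under taking ancestors in $S$.  In particular it is connected.  Let
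$p\in Y\setminus P$ be a \emph{source}, and let $0<r\leq\phi(p)/16$.  For
$q,u\in Y$ put
\[
 \eta(q,u)=h(q)+d_Y(q,u)-h(u),\qquad
 D_p(u)=\min_{q\in Q_p}\{h(p)-h(q)+2\eta(q,u)\}.
\]
The \emph{petal} of $p$ with radius $r$ is $Z=\{u\in Y:D_p(u)<r\}$, and
its vertices are \emph{captured} by $p$.  Its \emph{portal} is the edge
$ab$ of $Q_p$ with $h(b)\leq h(p)-r<h(a)$.  To \emph{carve} the petal is
to replace $Y$ by $Y\setminus Z$ and to create the child instance
$(Z,a,P')$, where $P'$ is the part of $Q_p$ from $a$ to $p$.
Lemma~\ref{lem:petal} shows that this is well defined.

\medskip
\noindent\begin{minipage}{\linewidth}
\hrule\smallskip
\noindent\textbf{Algorithm 1.}\quad\textsc{SampleTree}$(G,\ell,\mu)$
\smallskip

\small
\noindent Start with the instance $(V,o,\{o\})$ for an arbitrary $o$, with
residual $Y=V$ and rate $\Lambda=0$.  In round $j=0,1,2,\dots$, every
instance that was created before this round and has $Y\neq P$ performs one
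\emph{sweep}:
\begin{enumerate}[label=\arabic*.,leftmargin=2em]
\item Set $\Lambda\leftarrow\max\{2\Lambda,\ 8/\max_{u\in Y}\phi(u)\}$.
Call $p\in Y$ \emph{awake} if $\Lambda\phi(p)\geq8$.
\item Scan the awake vertices in nonincreasing order of $\phi$, skipping
those that have left $Y$.  \emph{Test} each scanned vertex $p$ by
\emph{selecting} it with probability
\[
 s_p=\min\bigl\{1,\ e^{\Lambda\phi(p)}\nu(p)/M(p)\bigr\}.
\]
When $p$ is selected, do the following before the scan continues.
\begin{enumerate}[label=(\alph*)]
\item Draw an exponential variable $\xi$ of mean one and put
$r=\phi(p)/32+\xi/(64\Lambda)$.
\item If $r>\phi(p)/16$, \emph{abort}: end this sweep, keeping the petals
already carved.
\item Otherwise carve the petal $Z$ of $p$ with radius $r$.  The child
starts with residual $Z$ and the current rate $\Lambda$.
\end{enumerate}
\end{enumerate}
When every instance has $Y=P$, return the union $T$ of all protected paths
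and all portals.
\smallskip\hrule
\end{minipage}

\section{Petals and a monotone scale}
\label{sec:geometry}

The statements of this section hold for all choices of sources and of
radii $0<r\leq\phi(p)/16$.

\begin{lemma}[The scale]
\label{lem:scale}
In every instance, $h$ is $1$-Lipschitz and $\phi$ is $3$-Lipschitz for
$d_X$.  Moreover,
\[
 t(u)\leq\ell(Q_u)\leq\phi(u)\leq\min\{3t(u),h(u)\}\qquad(u\in X).
\]
In particular, $\phi$ vanishes exactly on $P$.
\end{lemma}

\begin{proof}
Halving only shortens edges, so $h$ is $1$-Lipschitz and
$h\leq d_X(o,\cdot)$.  Hence $\phi$ is $3$-Lipschitz and $\phi\leq h$.
Since $\phi=0$ on $P$, also $\phi\leq3t$.  The triangle inequality gives
\begin{equation}
\label{eq:gain}
 \phi(u)-\phi(y)\geq2\bigl(h(u)-h(y)\bigr)-d_X(y,u)\qquad(u,y\in X).
\end{equation}
Let $y\in P$ be the first vertex of $Q_u$.  The tail uses no edge of $P$,
so $h(u)-h(y)=\ell(Q_u)\geq d_X(y,u)\geq t(u)$.  Thus \eqref{eq:gain}
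gives $\phi(u)\geq\ell(Q_u)$.
\end{proof}

\begin{lemma}[One petal]
\label{lem:petal}
The function $D_p$ is $4$-Lipschitz for $d_Y$, and $D_p(p)=0$.  The portal
$ab$ exists, $(Z,a,P')$ is an instance with $\ell(P')<r$, and
$Y\setminus Z$ is a residual containing $b$.  If $h'$ and $\phi'$ are the
functions of the child, then every $u\in Z$ satisfies
\begin{align}
 0\leq\phi'(u)&\leq\phi(u)-\tfrac{13}{16}\phi(p),\label{eq:drop}\\
 2h'(u)+\ell_{ab}&\leq2\bigl(h(u)-h(b)\bigr)
   \leq6\bigl(\phi(u)-\phi(b)\bigr).\label{eq:portal}
\end{align}
\end{lemma}

\begin{proof}
Since $h$ is $1$-Lipschitz for $d_X\leq d_Y$, each function
$\eta(q,\cdot)$ is nonnegative and $2$-Lipschitz for $d_Y$.  The claims
about $D_p$ follow.  The portal exists because
$r<\phi(p)/3\leq\ell(Q_p)$.  The path $P'$ has length $h(p)-h(a)<r$, and
it is shortest in $X$ because $h$ is $1$-Lipschitz.

Put $\tau=h(p)-r$.  A vertex $u\in Y$ lies in $Z$ exactly when it has a
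\emph{witness}, meaning a vertex $q\in Q_p$ with
\begin{equation}
\label{eq:witness}
 2\eta(q,u)<h(q)-\tau.
\end{equation}
Every witness lies on $P'$, and every vertex of $P'$ is its own witness.
If $y$ is on a shortest $q$--$u$ path of $Y$, then
$\eta(q,y)=\eta(q,u)-\eta(y,u)\leq\eta(q,u)$.  So a shortest path from a
witness to $u$ stays in $Z$.  Therefore $Z$ is connected and $(Z,a,P')$ is
an instance.

Fix $u\in Z$ with witness $q$, and write $\eta=\eta(q,u)$.  From
$d_Y(q,u)\geq h(q)-h(u)$ we get $h(q)\leq h(u)+\eta/2$.  Together with
\eqref{eq:witness} this gives
\begin{equation}
\label{eq:excess}
 0\leq\eta<\tfrac23\bigl(h(u)-\tau\bigr).
\end{equation}
In particular $h(u)>\tau$, which shows $b\notin Z$.  In the child, follow
the halved path $P'$ from $a$ to $q$ and then go to $u$.  By
\eqref{eq:witness},
\begin{equation}
\label{eq:childheight}
 2h'(u)\leq h(q)-h(a)+2d_Y(q,u)
 =2h(u)-h(a)-h(q)+2\eta<2h(u)-h(a)-\tau.
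\end{equation}
Adding $\ell_{ab}=h(a)-h(b)$ and using $\tau\geq h(b)$ proves the first
inequality of \eqref{eq:portal}.  By \eqref{eq:excess}, the route from $b$
through $q$ to $u$ has length
$h(u)-h(b)+\eta\leq\frac53(h(u)-h(b))$.  Substituting this into
\eqref{eq:gain} proves the second inequality.

The route from $p$ through $q$ to $u$ has length
\[
 h(u)-h(p)+2\bigl(h(p)-h(q)\bigr)+\eta\leq h(u)-h(p)+2r.
\]
So \eqref{eq:gain} gives $\phi(u)-\phi(p)\geq h(u)-h(p)-2r=h(u)-\tau-3r$.
Lemma~\ref{lem:scale} for the child and \eqref{eq:childheight} now yield
\[
 0\leq\phi'(u)\leq h'(u)\leq h(u)-\tau\leq\phi(u)-\phi(p)+3r.
\]
This proves \eqref{eq:drop}.  It also shows $\phi(u)>0$, so $Z$ avoids
$P$.

Finally, let $y\in Y$ be a child of $u$ in $S$.  The edge $uy$ is not on
$P$, so $h(y)=h(u)+\ell_{uy}$ and $\eta(q,y)\leq\eta(q,u)$.  Hence
$y\in Z$, and $Y\setminus Z$ is closed under ancestors.
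\end{proof}

\begin{lemma}[Tree distances]
\label{lem:tree}
If the algorithm stops, then $T$ is a spanning tree of $G$.  For every
instance $X$ that it created, with scale $\phi$,
\[
 d_T(u,v)\leq12\phi(v)+38\,d_X(u,v)\qquad(u,v\in X).
\]
\end{lemma}

\begin{proof}
Let $T_X$ be the union of $P$, the portals of the petals $Z$ of $X$, and
the graphs $T_Z$.  We show by induction on $|X|$ that $T_X$ is a spanning
tree of $X$ with $d_{T_X}(o,u)\leq2h(u)$.  The petals and $P$ partition
$X$, and each portal leads to a later petal or to $P$.  So $T_X$ is a
spanning tree.

Put $\pi(u)=u$ for $u\in P$.  Going through the petals in reverse order,
put $\pi(u)=\pi(b)$ when $u$ is in the petal with portal $ab$.  For such a
vertex, the induction hypothesis and \eqref{eq:portal} give
\[
 d_{T_X}(u,b)\leq2h'(u)+\ell_{ab}\leq2(h(u)-h(b))\leq6(\phi(u)-\phi(b)).
\]
Write $\lambda(u)=h(u)-h(\pi(u))$.  Summing along the portals from $u$ to
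$\pi(u)$, we obtain
\[
 d_{T_X}(u,\pi(u))\leq2\lambda(u)\leq6\phi(u).
\]
Distances along $P$ are twice the differences of $h$.  Hence
$d_{T_X}(o,u)\leq2h(u)$, which completes the induction.

For $u,v\in X$ we have
$|h(\pi(u))-h(\pi(v))|\leq d_X(u,v)+|\lambda(u)-\lambda(v)|$.  Since
$T_X\subseteq T$,
\begin{align*}
 d_T(u,v)&\leq2\lambda(u)+2\lambda(v)+2|\lambda(u)-\lambda(v)|+2d_X(u,v)\\
 &\leq12\max\{\phi(u),\phi(v)\}+2d_X(u,v).
\end{align*}
It remains to use $\phi(u)\leq\phi(v)+3d_X(u,v)$.
\end{proof}

\section{Charge bounds for a single vertex}
\label{sec:charges}

\subsection{Rates and charges}

Fix $v\in V$, and let $\F_j$ be the history before round $j$.  At the
start of each round the residuals partition $V$.  Let $Y_j$ be the
residual containing $v$ at the start of round $j$, let $X_j$ be its
instance, and let $\phi_j$ be the scale of $v$ there.  If $\phi_j>0$, let
$\Lambda_j$ be the rate used by $X_j$ in this round, and define the
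\emph{charge}
\[
 x_j=\Lambda_j\phi_j.
\]
Put $x_j=0$ if $\phi_j=0$.  In discussing round $j$, the symbols
$\phi,t,M$ refer to $X_j$.  Define an inner and an outer set by
\[
 I_j=B_{Y_j}(v,\phi_j/256),\qquad
 N_j=\{u\in X_j:t(u)\leq6\phi_j\}.
\]
All these objects are determined by $\F_j$.  We have
$Y_{j+1}\subseteq Y_j$, and \eqref{eq:drop} gives $\phi_{j+1}\leq\phi_j$.
With Lemma~\ref{lem:scale}, this implies
\begin{equation}
\label{eq:inner}
 I_{j+1}\subseteq I_j\subseteq N_j,\qquad
 \tfrac{253}{256}\phi_j\leq\phi(u)\leq\tfrac{259}{256}\phi_j
 \quad(u\in I_j).
\end{equation}
Step~1 of the sweep gives $x_0\leq8$ and, whenever $\phi_{j+1}>0$,
\begin{equation}
\label{eq:rates}
 \Lambda_{j+1}\geq2\Lambda_j,\qquad
 x_{j+1}\leq\max\{2\Lambda_j\phi_{j+1},\,8\}.
\end{equation}
Every source is awake, so \eqref{eq:drop} also shows that
\begin{equation}
\label{eq:floor}
 \text{$v$ can be captured in round $j$ only if $x_j\geq4$.}
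\end{equation}

For the Ramsey bound we must allow a mild bias in the random choices.  A
law $\Q$ on executions is \emph{tame} for $v$ if
\[
 \Q[A\mid\F_j]\leq e^{x_j/8}\Pr[A\mid\F_j]
\]
for every $j$ and every event $A$ concerning the outcome of round $j$.
The true law of the algorithm is tame.  For $0<\beta\leq1$, let
$\sigma_\beta$ be the first $j$ with $\phi_j=0$ or $\nu(I_j)<\beta$, and
let $\sigma_\beta=\infty$ if there is none.  By monotonicity,
$j<\sigma_\beta$ holds exactly when $\phi_j>0$ and $\nu(I_j)\geq\beta$.
Fix the constants
\[
 \theta=e^{-48},\qquad\gamma=\theta/32,\qquad C_1=480/\gamma.
\]

\begin{theorem}[Charge bound]
\label{thm:charge}
For every tame law $\Q$ and every $0<\beta\leq1$,
\[
 \E_\Q\sum_{j<\sigma_\beta}x_j\leq C_1\log\frac2\beta.
\]
\end{theorem}

\subsection{Productive rounds and telescoping}

Call a round $j$ with $\phi_j>0$ \emph{productive} if
\[
 \phi_{j+1}=0\qquad\text{or}\qquad
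 \nu(I_{j+1})\leq e^{-\gamma x_j}\nu(N_j).
\]

\begin{lemma}[Productive charges]
\label{lem:productive}
In every execution, the productive rounds $j$ with $j+1<\sigma_\beta$ have
total charge at most $(56/\gamma)\log(1/\beta)$.
\end{lemma}

\begin{proof}
It suffices to treat a finite set of such rounds.  Each of them satisfies
\[
 \gamma x_j\leq\log\frac{\nu(N_j)}{\nu(I_{j+1})},\qquad
 \nu(I_{j+1})\geq\beta.
\]
Group the rounds by the value of $\lfloor\lg\phi_j\rfloor$, and let
$j_1<j_2<\cdots$ be the last rounds of the groups.  Within a group the
scales differ by less than a factor two, while the rates at least double
from round to round.  So the $i$th group has total charge at most
$4x_{j_i}$.

We claim that $N_{j_{i+14}}\subseteq I_{j_i+1}$ whenever $j_{i+14}$
exists.  Write $j'=j_{i+13}$ and $j''=j_{i+14}$.  Since
$\phi_{j''}<\phi_{j'}$, the instance $X_{j''}$ was carved in a round $l$
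with $j'\leq l<j''$.  Hence $X_{j''}\subseteq Y_l\subseteq Y_{j_i+1}$.  By
\eqref{eq:drop} its source had scale at most $\frac{16}{13}\phi_l$, so its
protected path has length less than $\phi_l/13\leq\phi_{j'}$.  Passing
through this path, every $u\in N_{j''}$ satisfies
\[
 d_{X_{j''}}(u,v)\leq6\phi_{j''}+\phi_{j'}+\phi_{j''}
 \leq8\phi_{j'}\leq8\cdot2^{-11}\phi_{j_{i+1}}
 \leq\phi_{j_i+1}/256.
\]
This proves the claim.

Consequently, for $i$ in a fixed residue class modulo $14$, the terms
$\log(\nu(N_{j_i})/\nu(I_{j_i+1}))$ telescope to at most $\log(1/\beta)$.
The total charge is at most $4\cdot14\,\gamma^{-1}\log(1/\beta)$.
\end{proof}

\subsection{The outcome of one sweep}

Call round $j$ \emph{contracting} if $v$ is captured by a source $p$ with
$\phi(p)\geq\frac{15}{16}\phi_j$.  In that case \eqref{eq:drop} gives
$\phi_{j+1}\leq\frac{61}{256}\phi_j\leq\phi_j/4$.  The probabilities in
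the next two lemmas are taken under the true law, conditionally on $\F_j$.

\begin{lemma}[Large charge]
\label{lem:large}
If $x_j\geq16$, the probability that round $j$ is neither productive nor
contracting is at most $2e^{-x_j/2}$.
\end{lemma}

\begin{proof}
Put $y=\frac{15}{16}x_j$, and call $p\in Y_j$ \emph{early} if
$\Lambda_j\phi(p)\geq y$.  The early vertices are awake and form an
initial segment of the scan.  By \eqref{eq:inner} they include $I_j$.

A selected vertex $p$ aborts the sweep when $\xi>2\Lambda_j\phi(p)$.  An
abort at $p$ therefore has probability at most
\[
 s_pe^{-2\Lambda_j\phi(p)}\leq e^{-\Lambda_j\phi(p)}\nu(p)/M(p).
\]
For $i\geq0$, consider the vertices with
$2^iy\leq\Lambda_j\phi(p)<2^{i+1}y$.  For each of them, $M(p)$ is at least
their total mass.  So the probability of an abort at an early vertex is at
most $\sum_{i\geq0}e^{-2^iy}\leq2e^{-y}\leq e^{-x_j/2}$.

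Call the test of $p$ \emph{close} if, at that moment, $v$ is in the
current residual $Y$ and $d_Y(p,v)\leq\phi_j/256$.  Then $p\in I_j$ and
$D_p(v)\leq\phi_j/64<\phi(p)/32$.  So if a close test selects its vertex,
either the sweep aborts or $v$ is captured, and no close test follows.
Let $\Sigma$ be the sum of $s_p$ over all close tests.  Whether a test is
close is known before its coin is tossed.  Hence $\E\Sigma$ is the
expected number of selections in close tests, and $\E\Sigma\leq1$.

Suppose that no early vertex aborts and that the round is neither
contracting nor productive.  Then $v$ stays in the current residual while
the early vertices are scanned, and no close test makes a selection.  Let
$p\in I_{j+1}$.  It is early, and at its turn the current residual
contains $Y_{j+1}$.  So $p$ has a close test.  It is not selected, and
thus $s_p<1$.  Also $M(p)\leq\nu(N_j)$, because $5\phi(p)\leq6\phi_j$ and
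$t\leq\phi$.  It follows that
\[
 \Sigma\geq e^{y}\,\frac{\nu(I_{j+1})}{\nu(N_j)}
 \geq e^{y-\gamma x_j}\geq e^{x_j/2}.
\]
By Markov's inequality, this has probability at most $e^{-x_j/2}$.
\end{proof}

\begin{lemma}[Bounded charge]
\label{lem:small}
If $0<x_j<32$, the probability that $v$ is captured in round $j$ and the
round is not productive is at most $2e^{-8}$.
\end{lemma}

\begin{proof}
Since $1-\theta\leq e^{-\gamma x_j}$, the round is productive whenever
$\nu(I_{j+1})<(1-\theta)\nu(N_j)$.  We may therefore assume
$\nu(I_j)\geq(1-\theta)\nu(N_j)$.  Let $\rho\geq0$ be the least radius for
which the ball $W=B_{Y_j}(v,\rho)$ has
\[
 \nu(W)\geq(1-\theta)\nu(N_j).
\]
Then $\rho\leq\phi_j/256$ and $W\subseteq I_j\subseteq N_j$.

Call an awake vertex $p$ \emph{relevant} if $\phi(p)\leq\frac54\phi_j$.
By \eqref{eq:drop} and \eqref{eq:inner}, the source of any petal meeting
$W$ is relevant, since $\frac{16}{13}\cdot\frac{259}{256}<\frac54$.  A
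relevant vertex lies in $N_j$ and has $\Lambda_j\phi(p)\leq40$.  It also
has $\phi(p)\geq8/\Lambda_j>\phi_j/4$, so $M(p)\geq\nu(W)$ by
\eqref{eq:inner}.  The probability that some relevant vertex outside $W$
is selected is therefore at most
\[
 e^{40}\,\frac{\nu(N_j\setminus W)}{\nu(W)}
 \leq\frac{e^{40}\theta}{1-\theta}\leq2e^{-8}.
\]

Suppose that this does not happen and that $v$ is captured.  The first
petal that meets $W$ then has its source $p$ in $W$, and all of $W$ is
still in the residual just before that petal is carved.  There is a
$p$--$v$ path in $W$ of length at most $\rho$.  On this path
$D_p\leq4\rho\leq\phi_j/64<\phi(p)/32$, so the petal contains the whole
path.  The source lies on the protected path of the child, and
Lemma~\ref{lem:scale} gives $\phi_{j+1}\leq3\rho$.

If $\rho=0$, then $\phi_{j+1}=0$.  Otherwise
$I_{j+1}\subseteq B_{Y_j}(v,3\rho/256)$, which has mass less than
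$(1-\theta)\nu(N_j)$ by the minimality of $\rho$.  In both cases the round
is productive.
\end{proof}

\subsection{Summing the charges}

\begin{proof}[Proof of Theorem~\ref{thm:charge}]
Call a round with $\phi_j>0$ \emph{bad} if it is not productive and at
least one of the following holds: $x_j\geq16$ and the round is not
contracting, or $x_j<32$ and $v$ is captured.  Lemmas~\ref{lem:large}
and~\ref{lem:small} and tameness give
\begin{equation}
\label{eq:bad}
 \Q[\text{round $j$ is bad}\mid\F_j]\leq2e^{-6}+2e^{-4}<\tfrac1{20}.
\end{equation}

Fix an integer $H$, and put $J=\min\{H,\sigma_\beta\}$ and
$\Psi=\sum_{j<J}x_j$.  By \eqref{eq:rates}, $x_j\leq8\cdot2^j$, so $\Psi$
is bounded.  \emph{Mark} an index $j\leq J-2$ if $x_j\geq4$ and round $j$
is productive or bad.  A marked index satisfies $x_{j+1}\leq2x_j$ by
\eqref{eq:rates}.

A round with $16\leq x_j<32$ is always productive or bad, since a
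contracting round captures $v$.  Together with \eqref{eq:rates} and
\eqref{eq:floor}, this shows that an unmarked index $j\leq J-2$ is of one
of two kinds:
\begin{itemize}
\item \emph{falling}: $x_j\geq32$ and the round is contracting, so that
$x_{j+1}\leq x_j/2$;
\item \emph{rising}: $x_j<16$ and $v$ is not captured, so that
$2x_j\leq x_{j+1}<32$.
\end{itemize}
A rising index cannot be followed directly by a falling one.

Cut the sequence $0,\dots,J-1$ after each marked index.  Every block
consists of falling indices, then rising indices, and then its last index.
Its total charge is at most twice its first charge plus twice its last
charge.  In the final block the second of these terms can be replaced by
$64$: either the block has no rising index and that term is not needed, or
its last charge is below $32$.  Every other block ends with a marked
index.  The first charge of a block is either $x_0\leq8$ or at most twice
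the preceding marked charge.  Therefore
\[
 \Psi\leq80+6\sum_{j\text{ marked}}x_j.
\]

The event $j<J$ and the value $x_j$ are determined by $\F_j$.  By
\eqref{eq:bad}, the bad rounds with $j<J$ have expected total charge at
most $\E_\Q\Psi/20$.  Lemma~\ref{lem:productive} bounds the marked
productive rounds.  Hence
\[
 \E_\Q\Psi\leq80+\frac{336}\gamma\log\frac1\beta+\frac3{10}\E_\Q\Psi,
\]
which gives $\E_\Q\Psi\leq C_1\log(2/\beta)$.  Let $H\to\infty$.
\end{proof}

\section{Running time}
\label{sec:time}

\begin{theorem}[Nearly linear implementation]
\label{thm:time}
Algorithm~1 stops almost surely and can be implemented in expected time
$O(m\log n+n\log^2n)$.
\end{theorem}

\begin{proof}
Give each vertex the cost $\deg_G(u)+\log n$, and store at each vertex the
name of its current instance.  We run Dijkstra's algorithm with Fibonacci
heaps, which take amortized time $O(1)$ per insertion or key decrease and
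$O(\log n)$ per deletion~\cite{FT}.

Creating an instance takes two shortest-path computations, for $h$ and
$d_X(o,\cdot)$, and one sort by $\phi$.  The tree $S$ is obtained by
resetting the parents along $P$.  One pass over the sorted list gives all
values $M(u)$.  The time is proportional to the total cost of the vertices
of $X$.  We keep $Y\setminus P$ as a doubly linked list in sorted order.

To carve a petal, give each oriented edge $(y,z)$ of $Y$ the nonnegative
length $2(\ell_{yz}+h(y)-h(z))$, and give each $q\in Q_p$ the initial key
$h(p)-h(q)$.  Dijkstra's algorithm then computes $D_p$.  We insert a
vertex only when its key is below $r$.  The initial vertices with such
keys are those of $P'$, which are found by following parents from $p$.
Every inserted vertex belongs to $Z$.  So carving $Z$ and creating its
instance take time proportional to the total cost of the vertices of $Z$.

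The rest of a sweep takes constant time per awake vertex.  Step~1 ensures
that there is at least one awake vertex, which pays for visiting the
instance in a list of unfinished instances.

Thus, after the first instance is created in time $O(m+n\log n)$, a vertex
$v$ pays at most a constant times its cost in each round in which it is
awake or captured, and nothing in other rounds.  By \eqref{eq:floor}, the
rounds in which it pays have $x_j\geq4$.  Apply Theorem~\ref{thm:charge}
with $\beta=1/(2n)$.  Since $\nu(I_j)\geq\nu(v)\geq\beta$, the sum there
covers all rounds with $\phi_j>0$.  So $v$ pays in at most
$C_1\log(4n)/4$ rounds in expectation.  Summing over $v$ proves the time
bound.  In particular, the number of sweeps is almost surely finite.
\end{proof}

\section{Padding and stretch}
\label{sec:stretch}

We keep the notation of Section~\ref{sec:charges}.

\begin{lemma}[Padding in one round]
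\label{lem:padding}
Condition on $\F_j$, and suppose $\phi_j>0$.  For every $\rho\geq0$,
\[
 \Pr\bigl[B_{Y_j}(v,\rho)\subseteq Y_{j+1}\bigr]\geq e^{-512\Lambda_j\rho}.
\]
\end{lemma}

\begin{proof}
Let $W=B_{Y_j}(v,\rho)$.  The inclusion fails only if the first petal that
meets $W$ does not contain $W$.

Consider a radius $r$ drawn for a source $p$ while the current residual
still contains $W$, and condition on everything before this draw.  Put
$D=\min_{u\in W}D_p(u)$.  Any two vertices of $W$ are joined inside $W$ by
a path of length at most $2\rho$, so $D_p\leq D+8\rho$ on $W$.  Call the
draw \emph{reaching} if $r>D$, and \emph{dangerous} if
$D<r\leq D+8\rho$.  The radius is a constant plus an exponential variable
of rate $64\Lambda_j$.  By memorylessness,
\[
 \Pr[\text{dangerous}]\leq
 \bigl(1-e^{-512\Lambda_j\rho}\bigr)\Pr[\text{reaching}].
\]
A reaching draw either aborts the sweep or removes a vertex of $W$.  So at
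most one of the draws under consideration is reaching.  Summing over these
draws, the expected number of dangerous ones is at most
$1-e^{-512\Lambda_j\rho}$.  The inclusion can fail only at a dangerous
draw.
\end{proof}

We will also use the following fact.  If $B_G(v,\rho)\subseteq Y$, then
$Y$ contains a shortest path of $G$ from $v$ to each vertex of this ball.
In particular, $B_G(v,\rho')=B_Y(v,\rho')$ for all $\rho'\leq\rho$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $C=2^{14}C_1<10^{30}$.  Theorem~\ref{thm:time} gives the running
time.  It also shows that almost surely $\phi_j=0$ for some $j$.

\smallskip\noindent\emph{Part (i).}
Put $d=d_G(u,v)$, $W=B_G(v,d)$, and $\beta=\nu(W)$.  Let $\kappa$ be the
first $j$ for which $\phi_j<256d$ or $W\not\subseteq Y_{j+1}$.  Then
$W\subseteq Y_\kappa\subseteq X_\kappa$, and Lemma~\ref{lem:tree} gives
\[
 d_T(u,v)\leq12\phi_\kappa+38d.
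\]
Let $A_j$ be the event that $W\subseteq Y_j$ and $\phi_j\geq256d$.  It is
determined by $\F_j$.  On $A_j$ we have $W=B_{Y_j}(v,d)\subseteq I_j$, so
$j<\sigma_\beta$.  By Lemma~\ref{lem:padding}, the conditional probability
that $W\not\subseteq Y_{j+1}$ is then at most $512\Lambda_jd$.  Therefore
Theorem~\ref{thm:charge} gives
\[
 \E\phi_\kappa
 \leq256d+\sum_j\E\bigl[\mathbf1_{A_j}\,\phi_j\cdot512\Lambda_jd\bigr]
 \leq256d+512\,C_1d\log\frac2\beta.
\]
Since $\beta\geq\mu(W)/2$, we have $\log(2/\beta)\leq2\log(2/\mu(W))$.
Thus
\[
 \E\,d_T(u,v)\leq3110\,d+12288\,C_1d\log\frac2{\mu(W)}
 \leq Cd\log\frac2{\mu(W)}.
\]

\smallskip\noindent\emph{Part (ii).}
Put $K=1024\,C_1k$ and $\beta=\nu(B_G(v,\rho))$.  Call round $j$
\emph{safe} if
\[
 \phi_j\leq K\rho\qquad\text{or}\qquad
 B_{Y_j}(v,\phi_j/K)\subseteq Y_{j+1}.
\]
Since $Y_0=V$ and the scales do not increase, induction on $j$ shows that
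\begin{equation}
\label{eq:ambient}
 B_{Y_j}(v,\phi_j/K)=B_G(v,\phi_j/K)
\end{equation}
whenever $\phi_j>K\rho$ and all rounds before $j$ are safe.

Suppose that all rounds are safe.  Given $u$, put
$R=\max\{\rho,d_G(u,v)\}$, and let $j$ be the first index with
$\phi_j\leq KR$.  Then $B_G(v,R)\subseteq Y_j$.  This is clear for $j=0$,
and for $j\geq1$ it follows from \eqref{eq:ambient} and safety in round
$j-1$.  Lemma~\ref{lem:tree} gives $d_T(u,v)\leq(12K+38)R\leq CkR$.  It
remains to bound the probability that all rounds are safe.

Let $\omega_j=\Pr[\text{round $j$ is safe}\mid\F_j]$.  If
$\phi_j\leq K\rho$, then $\omega_j=1$.  Otherwise
Lemma~\ref{lem:padding} gives $\omega_j\geq e^{-512x_j/K}$.  Let $\Q$ be
the law obtained by running the rounds one after another, each conditioned
on being safe given its past.  It is tame because $512/K\leq1/8$.

Under $\Q$ all rounds are safe.  If $\phi_j>K\rho$, then
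\eqref{eq:ambient} and $K\geq256$ give $B_G(v,\rho)\subseteq I_j$, so
$j<\sigma_\beta$.  On histories of $H$ safe rounds, $\Q$ has density
$\prod_{j<H}\omega_j^{-1}$ with respect to the true law.  Jensen's
inequality and Theorem~\ref{thm:charge} therefore give
\[
 \Pr[\text{the first $H$ rounds are safe}]
 =\E_\Q\prod_{j<H}\omega_j
 \geq\exp\Bigl(-\frac{512}K\,\E_\Q\sum_{j<\sigma_\beta}x_j\Bigr)
 \geq\Bigl(\frac\beta2\Bigr)^{1/(2k)}.
\]
Let $H\to\infty$, and use
$\beta/2\geq\mu(B_G(v,\rho))/4\geq(\mu(B_G(v,\rho))/2)^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ramsey}]
Put $s=|U|$.  For $s=1$, take a shortest-path tree.  For $s\geq2$, apply
Theorem~\ref{thm:main}(ii) with $\mu$ uniform on $U$, with $\rho=0$, and
with $2k$ in place of $k$.  Each $v\in U$ has stretch at most $2Ck$ to all
vertices with probability at least $(2s)^{-1/(2k)}\geq s^{-1/k}$.  So some
tree serves at least $s^{1-1/k}$ vertices of $U$.

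For the second statement, start with $U=V$ and repeatedly remove the
served vertices.  By Bernoulli's inequality,
$(s-s^{1-1/k})^{1/k}\leq s^{1/k}-1/k$.  Each tree thus lowers $|U|^{1/k}$
by at least $1/k$, and at most $kn^{1/k}$ trees are used.
\end{proof}

\section{Explicit distributions for distances and capacities}
\label{sec:explicit}

We use multiplicative weights with variable step sizes, as
in~\cite{GK,Racke,Haj}, and include the short proof.

\begin{lemma}[From samples to a distribution]
\label{lem:mw}
Associate a nonzero vector $a_T\in\mathbb R_{\geq0}^d$ with each spanning
tree.  Suppose that for every positive $y\in\mathbb R^d$ one can sample a
tree with $\E\langle y,a_T\rangle\leq\|y\|_1$.  Then an expected number
$O(d\log2d)$ of samples suffices to find a distribution on $O(d\log2d)$
trees under which each coordinate of $a_T$ has mean at most $6$.
\end{lemma}

\begin{proof}
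Start with $z=0$, and repeat the following step while
$\|z\|_\infty<2\lg(2d)$.  Put $y_i=2^{z_i}$, and sample until
$\langle y,a_T\rangle\leq2\|y\|_1$.  By Markov's inequality this takes at
most two samples in expectation.  Give $T$ the weight
$\Delta=1/\|a_T\|_\infty$, and add $\Delta a_T$ to $z$.

Each step raises some coordinate by one, so there are $O(d\log2d)$ steps.
Since $2^s\leq1+s$ on $[0,1]$, a step multiplies $\sum_i2^{z_i}$ by at
most $1+2\Delta\leq8^\Delta$.  If $w$ is the total weight at the end, then
$\|z\|_\infty\leq\lg d+3w\leq\|z\|_\infty/2+3w$.  So the mean vector $z/w$
has all coordinates at most $6$.
\end{proof}

The support is reduced by the following published result.

\begin{theorem}[de Carli Silva, Harvey, and Sato~\cite{SHS}]
\label{thm:shs}
Let $A_1,\dots,A_N$ be positive semidefinite $d\times d$ matrices with sum
$A$, and let $0<\varepsilon<1$.  One can compute in deterministic
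polynomial time weights $w_i\geq0$, of which $O(d/\varepsilon^2)$ are
nonzero, such that $A\preceq\sum_iw_iA_i\preceq(1+\varepsilon)A$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
\emph{Distances.}
Use one coordinate for each ordered pair of distinct vertices, and let
$a_T(u,v)$ be $d_T(u,v)$ divided by the bound in
Theorem~\ref{thm:main}(i).  Lemma~\ref{lem:mw} gives probabilities $q_T$
on polynomially many trees that meet all these bounds within a factor $6$.

For $f\in T$, let $\chi_f\in\{0,1\}^V$ be the indicator vector of one
component of $T-f$, and put
$\Gamma_T=\sum_{f\in T}\ell_f\chi_f\chi_f^{\top}$.  This matrix is
positive semidefinite, and
\[
 (\mathbf e_u-\mathbf e_v)^{\top}\Gamma_T(\mathbf e_u-\mathbf e_v)=d_T(u,v).
\]
Apply Theorem~\ref{thm:shs} with $\varepsilon=1/2$ to the block-diagonal
matrices $q_T\operatorname{diag}(1,\Gamma_T)$ of order $n+1$.  We obtain
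$O(n)$ nonzero weights with
\[
 \sum_Tw_Tq_T\geq1,\qquad
 \sum_Tw_Tq_T\,d_T(u,v)\leq\frac32\sum_Tq_T\,d_T(u,v)\quad(u,v\in V).
\]
Normalizing the numbers $w_Tq_T$ proves part~(i).

\smallskip\noindent\emph{Capacities.}
For $f=uv$, put $\alpha_f=C\log(2/(\mu(u)+\mu(v)))$ and
$a_T(f)=L_T(f)/(\alpha_fc_f)$.  Given $y$, run Algorithm~1 with the
lengths $\ell_f=y_f/(\alpha_fc_f)$.  For an edge $e=uv$, the ball in
Theorem~\ref{thm:main}(i) contains both endpoints, so
$\E\,d_T(u,v)\leq\alpha_e\ell_e$.  The edge $e$ contributes $c_e$ to
$L_T(f)$ precisely when $f$ lies on its tree path.  Hence
\[
 \E\langle y,a_T\rangle=\E\sum_f\ell_fL_T(f)
 =\E\sum_{e=uv}c_e\,d_T(u,v)
 \leq\sum_ec_e\alpha_e\ell_e=\|y\|_1.
\]
Lemma~\ref{lem:mw} with $d=m$ gives the required distribution.  The loads
of a tree are computed in time $O(m\log n)$ from lowest common ancestors
and subtree sums.  So each of the $O(m\log n)$ samples costs expected time
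$O(m\log n+n\log^2n)$.

Finally, consider the linear program over the trees found that minimizes
$z\geq0$ subject to $q\geq0$, $\sum_Tq_T=1$, and
$\sum_Tq_Ta_T(f)\leq z$ for all $f$.  A basic optimal solution has at most
$m+1$ nonzero variables, and $z$ is one of them.  It therefore uses at
most $m$ trees.
\end{proof}

\paragraph{Routing.}
Suppose that a demand vector can be routed in $G$ with congestion one.
Its total demand across the cut of $T-f$ is at most $L_T(f)$, so routing
it along $T$ puts load at most $L_T(f)$ on $f$.  If every demand is split
among the trees according to the distribution in
Theorem~\ref{thm:explicit}(ii), the load on $f$ is at most
$6\alpha_fc_f$.  This gives the routing bounds stated in the introduction.

\section{Lower bounds}
\label{sec:lower}

The following standard examples show that the stretch bounds have the
right order.

\paragraph{Prioritized stretch.}
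Diamond graphs with $\Theta(j)$ vertices force expected stretch
$\Omega(\log j)$ on some edge~\cite{GNRS}.  Take such a graph with at most
$j$ vertices, rank its vertices first, and attach any number of leaves.
Some pair among the first $j$ vertices still has expected stretch
$\Omega(\log j)$.

\paragraph{Ramsey stretch.}
For all integers $d,g\geq3$ there is a connected $d$-regular graph of
girth at least $g$ with $n\leq d^g$ vertices~\cite{ErdosSachs}.  Give it
unit lengths.  If all vertices of $U'$ have stretch less than $g-1$ in a
spanning tree, then the tree contains every edge incident to $U'$.  Hence
$|U'|<2n/d\leq2n^{1-1/g}$.  For a fixed integer $k\geq4$, take $g=k-1$ and
let $d$ grow.  Serving $n^{1-1/k}$ vertices then requires stretch at least
$k-2$.

\paragraph{Support size.}
On the unit cycle, a distribution on $s$ spanning trees omits some edge
with probability at least $1/s$.  That edge has expected stretch at least
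$(n-1)/s$.  Logarithmic stretch therefore needs $\Omega(n/\log n)$ trees,
and the support in Theorem~\ref{thm:explicit}(i) is optimal within a
factor $O(\log n)$.

\begin{thebibliography}{99}
\small

\bibitem{ABN08}
I.~Abraham, Y.~Bartal, and O.~Neiman.
Nearly tight low stretch spanning trees.
In \emph{Proc.\ FOCS}, 2008.

\bibitem{ABN15}
I.~Abraham, Y.~Bartal, and O.~Neiman.
Embedding metrics into ultrametrics and graphs into spanning trees with
constant average distortion.
\emph{SIAM J.\ Comput.}, 44, 2015.

\bibitem{ACEFN}
I.~Abraham, S.~Chechik, M.~Elkin, A.~Filtser, and O.~Neiman.
Ramsey spanning trees and their applications.
\emph{ACM Trans.\ Algorithms}, 16, 2020.

\bibitem{AN}
I.~Abraham and O.~Neiman.
Using petal-decompositions to build a low stretch spanning tree.
In \emph{Proc.\ STOC}, 2012.

\bibitem{AKPW}
N.~Alon, R.~M. Karp, D.~Peleg, and D.~West.
A graph-theoretic game and its application to the $k$-server problem.
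\emph{SIAM J.\ Comput.}, 24, 1995.

\bibitem{AF}
R.~Andersen and U.~Feige.
Interchanging distance and capacity in probabilistic mappings.
arXiv:0907.3631, 2009.

\bibitem{Bartal}
Y.~Bartal.
Probabilistic approximation of metric spaces and its algorithmic
applications.
In \emph{Proc.\ FOCS}, 1996.

\bibitem{BFN}
Y.~Bartal, A.~Filtser, and O.~Neiman.
On notions of distortion and an almost minimum spanning tree with constant
average distortion.
arXiv:1609.08801, 2016.

\bibitem{CCGGP}
M.~Charikar, C.~Chekuri, A.~Goel, S.~Guha, and S.~Plotkin.
Approximating a finite metric by a small number of tree metrics.
In \emph{Proc.\ FOCS}, 1998.

\bibitem{SHS}
M.~K. de Carli Silva, N.~J.~A. Harvey, and C.~M. Sato.
Sparse sums of positive semidefinite matrices.
\emph{ACM Trans.\ Algorithms}, 12, 2016.  arXiv:1107.0088.

\bibitem{DHP}
I.~Dorkofikis, B.~Haeupler, M.~Probst Gutenberg, A.~Roeyskoe, A.~Sulser,
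and G.~Z\"ocklein.
Low-stretch spanning trees via smoothed analysis of Dijkstra's algorithm.
arXiv:2609.35136, 2026.

\bibitem{EEST}
M.~Elkin, Y.~Emek, D.~A. Spielman, and S.-H. Teng.
Lower-stretch spanning trees.
\emph{SIAM J.\ Comput.}, 38, 2008.

\bibitem{EFNprio}
M.~Elkin, A.~Filtser, and O.~Neiman.
Prioritized metric structures and embedding.
arXiv:1502.05543, 2015.

\bibitem{EFNterm}
M.~Elkin, A.~Filtser, and O.~Neiman.
Terminal embeddings.
arXiv:1603.02321, 2016.

\bibitem{ES}
M.~Elkin and I.~Shabat.
Near-optimal almost-Ramsey spanning tree covers, via layered clusterings.
arXiv:2612.01837, 2026.

\bibitem{ErdosSachs}
P.~Erd\H{o}s and H.~Sachs.
Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl.
\emph{Wiss.\ Z.\ Martin-Luther-Univ.\ Halle-Wittenberg Math.-Natur.\
Reihe}, 12, 1963.

\bibitem{FRT}
J.~Fakcharoenphol, S.~Rao, and K.~Talwar.
A tight bound on approximating arbitrary metrics by tree metrics.
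\emph{J.\ Comput.\ System Sci.}, 69, 2004.

\bibitem{FZ}
A.~Filtser and G.~Zuzic.
Trees with benefits: Stochastic hop-constrained Ramsey-type embeddings
with logarithmic expected distortion.
arXiv:2612.11460, 2026.

\bibitem{FT}
M.~L. Fredman and R.~E. Tarjan.
Fibonacci heaps and their uses in improved network optimization
algorithms.
\emph{J.\ ACM}, 34, 1987.

\bibitem{GK}
N.~Garg and J.~K\"onemann.
Faster and simpler algorithms for multicommodity flow and other fractional
packing problems.
\emph{SIAM J.\ Comput.}, 37, 2007.

\bibitem{GNRS}
A.~Gupta, I.~Newman, Y.~Rabinovich, and A.~Sinclair.
Cuts, trees and $\ell_1$-embeddings of graphs.
\emph{Combinatorica}, 24, 2004.

\bibitem{Haj}
M.~Hajiaghayi.
Logarithmic embeddings into probabilistic spanning trees for distances and
capacities.
arXiv:2611.05189, 2026.

\bibitem{KPR}
R.~Kyng, M.~Probst Gutenberg, and T.~Rieder.
Random-shift revisited: Tight approximations for tree embeddings and
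$\ell_1$-oblivious routings.
arXiv:2510.09124, 2025.

\bibitem{MN}
M.~Mendel and A.~Naor.
Ramsey partitions and proximity data structures.
\emph{J.\ Eur.\ Math.\ Soc.}, 9, 2007.

\bibitem{Racke}
H.~R\"acke.
Optimal hierarchical decompositions for congestion minimization in
networks.
In \emph{Proc.\ STOC}, 2008.

\end{thebibliography}
\end{document}
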